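\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{definition}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Rem}{Remark}

\title[Category two and five critical points]{Closed manifolds of category two on which every function has at least five critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed smooth manifolds of Lusternik--Schnirelmann category $2$ on which every smooth function has at least $5$ critical points.
This answers the question of whether the minimal number of critical points on a closed manifold can exceed the category by more than two.
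The examples (i) are $4$-connected and occur in all sufficiently large dimensions, and (ii) have strong category $3$.
No restriction is placed on the degeneracy of the critical points.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider the gradient system
\begin{equation}\label{eq:ode}
\dot{x}(t)=-\nabla V(x(t))
\end{equation}
of a $C^\infty$ function $V$ on a closed connected Riemannian manifold $M$.
Let $\Crit(M)$ be the least possible number of equilibria of \eqref{eq:ode}, degenerate or not.
Let $\cat(M)$ be the least $k$ such that $M$ is covered by $k+1$ open sets that are contractible in $M$.
The Lusternik--Schnirelmann theorem says that $\Crit(M)\geq \cat(M)+1$ \cite[Thm~1.15]{CLOT}.
Equality holds for many manifolds, and a few are known with $\Crit(M)=\cat(M)+2$.
It has been an open problem whether
\begin{equation}\label{eq:question}
\Crit(M)\leq \cat(M)+2
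\end{equation}
can fail; see \cite[Open Problem~7.34]{CLOT} and the discussion following it, and \cite[Sec.~3]{KR}.

In this paper we show that \eqref{eq:question} fails in every sufficiently large dimension, already for manifolds of category $2$.

There were good reasons to expect \eqref{eq:question}.
The strong category $\Cat$, which is the least number of cone attachments needed to build a homotopy type from a point, is at most $\cat+1$ by work of Ganea and Takens (see \cite{Ganea67} and \cite[Ch.~3]{CLOT}).
Takens showed how to turn fillings by balls into functions with few critical points \cite{Takens}.
Cornea proved a stable form of \eqref{eq:question}: if $M$ is $2$-connected and $k$ is large, then $M\times D^k$ carries a function that is constant, maximal and regular on the boundary and has at most $\cat(M)+2$ critical points \cite{Cornea}.
In the other direction, Iwase \cite{Iwase02} and Lambrechts, Stanley and Vandembroucq \cite{LSV} found closed manifolds whose category does not drop when a point is removed, which forces $\Crit\geq\cat+2$.
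Complexes with $\Cat=\cat+1$ were found by Berstein and Hilton \cite{BH}, Dupont \cite{Dupont}, and Stanley \cite{Stanley}.
Our examples make these two losses occur together.

The link between critical points and cones comes from the global linearization theorem of Kvalheim and Sontag \cite{KS}.
Following Wilson \cite{Wilson} and Gr\"une, Sontag and Wirth \cite{GSW}, they use a level set of a Lyapunov function as a global cross-section.
This identifies the basin of an asymptotically stable equilibrium with a cone, with no hyperbolicity assumption.
We apply their construction, in backward time, to the unstable set of an arbitrary isolated critical point.
The cross-section is now only a compact set, but the unstable set is still a genuine cone, and this is more than the Lusternik--Schnirelmann argument uses.
Related descriptions appear in \cite{RS} in terms of the shape index, and in \cite{Cornea,ST} under tameness hypotheses on the critical point.

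The examples draw on three further ideas from the literature.
Attaching cells through stably trivial classes, including the Whitehead square on $\Sph^{15}$, comes from Iwase's counterexamples to Ganea's conjecture \cite{Iwase98}; see also \cite{Stanley}.
Passing to the boundary of a thickening is as in \cite{LSV}.
Finally, Neisendorfer \cite{Neisendorfer} and McGibbon \cite{McGibbon} deduced from Miller's theorem \cite{Miller} that certain large modifications of a space cannot be detected by maps to completed finite complexes.
We use such a modification to lower the category of the manifold while keeping the obstruction to having four critical points.

The result on critical points is Theorem~\ref{th:main}.
It follows from the homotopy-theoretic Theorem~\ref{th:complex} and the dynamical Proposition~\ref{prop:cone}.

\section{Results}\label{sec:results}

We state the result on critical points first.

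\begin{Th}\label{th:main}
For every sufficiently large $n$ there is a closed $4$-connected $C^\infty$ hypersurface $M\subset\R^{n+1}$ such that
\begin{equation*}
\cat(M)=2\quad\text{and}\quad \Crit(M)\geq 5.
\end{equation*}
Moreover, $\Cat(M)=3$.
\end{Th}

The next statement needs a definition.
Write $[\,\cdot\,,\cdot\,]$ for homotopy classes of maps.
For a map $i\colon A\to Y$, let $Y\cup_i CA$ be the mapping cone, in which $(a,0)$ is identified with $i(a)$ and $A\times\{1\}$ is collapsed to the vertex.
(The cone on the empty set is a point.)
Call a space $Z$ of CW homotopy type a \emph{weak two-cone} if there is a map $Y\cup_i CA\to Z$ such that
\begin{itemize}
\item $Y$ is normal and is the union of two open sets, each empty or contractible in $Y$, and
\item $[Z,T]\to[Y\cup_i CA,T]$ is bijective for every CW complex $T$.
\end{itemize}

\begin{Th}\label{th:complex}
There is a finite $4$-connected complex $X$ with the following properties.
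\begin{enumerate}
\item[(a)] If $N$ is a compact $C^\infty$ manifold with nonempty boundary and $N\simeq X$, then for all sufficiently large $R$ the closed manifold $M=\partial(N\times D^{R+1})$ has category $2$, and there is an $R$-connected map $X\to M$ with a left homotopy inverse.
\item[(b)] If there is a $(\dim X+2)$-connected map $X\to Z$ with a left homotopy inverse, then $Z$ is not a weak two-cone.
\end{enumerate}
\end{Th}

\begin{Rem}\label{rem:rational}
Rational category and rational strong category agree for simply connected closed manifolds \cite{CFL}.
The last assertion of Theorem~\ref{th:main} shows that the integral analogue is false.
Our obstruction is $2$-primary.
\end{Rem}

\begin{Rem}\label{rem:ineffective}
The complex $X$ is any sufficiently late term of a sequence $X_j$ described in \S\ref{sec:proofs}.
How late is decided by a compactness argument, so the proof gives no numerical value for the dimension at which Theorem~\ref{th:main} begins.
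\end{Rem}

The last result describes what happens at a single critical point, however degenerate.

\begin{Prop}\label{prop:cone}
Let $V$ be a $C^\infty$ function with finitely many critical points on a closed Riemannian manifold.
Let $c<c'$ be regular values such that $V^{-1}([c,c'])$ contains exactly one critical point $x_*$.
Put $Y=\{V\leq c\}$ and $Z=\{V\leq c'\}$.
Let $W^u$ be the set of points whose trajectories under \eqref{eq:ode} tend to $x_*$ as $t\to-\infty$, and let $A=W^u\cap V^{-1}(c)$.
Then $A$ is compact, $Y\cup W^u$ is homeomorphic to the mapping cone of the inclusion $A\subset Y$, and restriction $[Z,T]\to[Y\cup W^u,T]$ is bijective for every CW complex $T$.
\end{Prop}

\section{Proofs}\label{sec:proofs}

We start by deducing Theorem~\ref{th:main} from the other two results.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $X$ be as in Theorem~\ref{th:complex}, and let $N\subset\R^d$ be a smooth regular neighborhood of a polyhedron homotopy equivalent to $X$.
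Take $R\geq\dim X+4$ large enough for part (a).
After rounding corners, $M=\partial(N\times D^{R+1})$ is a $4$-connected hypersurface of dimension $n=d+R$ and category $2$.

Suppose that $V\colon M\to\R$ has at most four critical points.
By adding small multiples of bump functions that are constant near the critical points, we may assume that the critical values are distinct.
Apply Proposition~\ref{prop:cone} to the critical point with the second largest value.
The compact forward invariant set $Y$ contains at most two critical points.
By the Lusternik--Schnirelmann theorem it is covered by at most two open sets contractible in $Y$.
Hence $Z$ is a weak two-cone.

The flow deforms the complement of the maximum point onto $Z$, so the inclusion $Z\subset M$ is $(n-1)$-connected.
The map $X\to M$ of part (a) therefore factors, up to homotopy, through a $(\dim X+2)$-connected map $X\to Z$ with a left homotopy inverse.
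This contradicts part (b), so $\Crit(M)\geq5$.

If $\Cat(M)\leq2$, then $M$ is homotopy equivalent to the mapping cone of a map into a suspension.
This contradicts part (b) with $Z=M$.
Since $\Cat\leq\cat+1$, we get $\Cat(M)=3$.
\end{proof}

Next we prove Theorem~\ref{th:complex}.
We do not distinguish free from based homotopy classes of maps into simply connected spaces.
The adjoint of $\rho\colon\Sigma B\to T$ is written $\rho^\flat\colon B\to\Omega T$.
The $2$-completion of $T$ is written $T^\wedge$, and $\Z_2$ denotes the $2$-adic integers.
We identify $\pi_{k+1}(B,B')$ with $\pi_k$ of the homotopy fiber of $B'\to B$, so that relative classes can be precomposed with maps of spheres.
Precomposition with a suspension is additive.
If $\beta$ is a suspension and $x$ has degree $a$, then naturality of absolute and relative Whitehead products \cite{BM,Whitehead} gives
\begin{equation}\label{eq:natural}
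[y\circ\beta,x]=\pm[y,x]\circ\Sigma^{a-1}\beta.
\end{equation}
Besides textbook homotopy theory, we use the following four facts.

\begin{enumerate}
\item[(F1)] The Whitehead square $\omega=[\iota_{15},\iota_{15}]\in\pi_{29}(\Sph^{15})$ has order exactly $2$, and $\Sigma\omega=0$ \cite{Adams,Toda}.
Since $\Sph^{15}$ has eight independent vector fields, $\omega$ is an eightfold suspension \cite{James}.
In particular $\omega=\Sigma^6\delta$ for some $\delta\in\pi_{23}(\Sph^9)$.
The stable stems $\pi_4^s$ and $\pi_5^s$ vanish \cite{Toda}.

\item[(F2)] Let $T$ be a simply connected finite complex.
The space of based maps from a simply connected infinite loop space to $T^\wedge$ is weakly contractible \cite{McGibbon}.
By Zabrodsky's lemma \cite[Sec.~9]{Miller}, a principal fibration with such a fiber therefore induces a weak equivalence on spaces of maps to $T^\wedge$.
Also, two maps from a CW complex to $T^\wedge$ are homotopic if they are homotopic on every finite subcomplex \cite{Sullivan}.

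\item[(F3)] Over a connected CW complex $M$ there are Ganea fibrations $G_1\subset G_2\to M$, with fibers $F_1=\Omega M*\Omega M\subset F_2=\Omega M*\Omega M*\Omega M$.
The inclusion $F_1\subset F_2$ is nullhomotopic, and every map from a suspension to $M$ lifts to $G_1$.
One has $\cat(M)\leq2$ if and only if $G_2\to M$ has a homotopy section \cite[Ch.~1--2]{CLOT}.

\item[(F4)] The homotopy fiber $\Psi$ of $B\vee B'\to B\times B'$ is homotopy equivalent to $\Sigma\Omega B\wedge\Omega B'$.
Under this equivalence, the canonical map from $\Sigma\Psi$ to the cofiber $B\wedge B'$ is, up to sign, the smash product $\ev\wedge\ev$ of the evaluation maps \cite{Ganea65}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:complex}]
Step 1 constructs finite complexes $X_j$, and Step 2 proves (a) for all of them.
Steps 3--5 prove (b) for all large $j$.

\medskip
\noindent\emph{Step 1: the complexes.}
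Put
\begin{equation*}
\Lambda=\Sph^9\cup_\delta e^{24},\qquad K=\Sigma^6\Lambda=\Sph^{15}\cup_\omega e^{30},\qquad W=\Sph^5\vee\Sph^6\vee\Sph^6.
\end{equation*}
Let $x_1,x_2,x_3$ be the inclusions of the summands of $W$, of degrees $a_1=5$ and $a_2=a_3=6$.
Put
\begin{equation*}
w_1=[x_2,x_3],\qquad w_2=[x_3,x_1],\qquad w_3=[x_1,x_2].
\end{equation*}
The domain of $w_i$ is $S_i=\Sph^{16-a_i}$.
Let $\delta_i=\Sigma^{7-a_i}\delta$ and $K_i=\Sigma^{7-a_i}\Lambda=S_i\cup_{\delta_i}e^{31-a_i}$.
Each $\delta_i$ is a suspension, and $\Sigma^{a_i-1}\delta_i=\omega$.

Let $X_-$ be obtained from $W$ by attaching cells of dimensions $26,25,25$ along the maps $w_i\circ\delta_i$.
Let $\chi_i\in\pi_{31-a_i}(X_-,W)$ be the classes of these cells.
By \eqref{eq:natural}, the relative Whitehead product $[\chi_i,x_i]\in\pi_{30}(X_-,W)$ has boundary $\pm[w_i,x_i]\circ\omega$.
The signs are immaterial because $\omega$ is a suspension of order $2$.
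So the three boundaries sum to zero by the Jacobi identity, and there is $\theta\in\pi_{30}(X_-)$ with
\begin{equation}\label{eq:theta}
\theta\longmapsto[\chi_1,x_1]+[\chi_2,x_2]+[\chi_3,x_3]\in\pi_{30}(X_-,W).
\end{equation}

We are free to change $\theta$ by a class from $\pi_{30}(W)$, and we do so as follows.
Let $W_0=\Sph^5\vee\Sph^6$ consist of the first two summands of $W$, and let
\begin{equation*}
Q=W_0\cup_{w_3\circ\delta_3}e^{25}\subset X_-.
\end{equation*}
The product $Q\times\Sph^6$ is obtained from $L=(Q\times *)\cup(W_0\times\Sph^6)$ by attaching one $31$-cell, along $\theta'\in\pi_{30}(L)$ say.
The classes $w_1$ and $w_2$ vanish in $W_0\times\Sph^6$.
Hence the inclusion $Q\vee\Sph^6\subset L$ extends to a map $X_-\to L$ that sends the other two cells into $W_0\times\Sph^6$.
In $\pi_{30}(L,W_0\times\Sph^6)$ the image of $\theta$ is then $[\chi_3,x_3]$.
By the definition of the relative Whitehead product, so is the image of $\theta'$ if the cell is suitably oriented.
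Since $\pi_{30}(W)\to\pi_{30}(W_0\times\Sph^6)$ is onto, we may choose $\theta$ to map to $\theta'$.

Put $X_+=X_-\cup_\theta e^{31}$.
Our choice gives a map $g\colon X_+\to Q\times\Sph^6$ of degree one on top cells.
Write $q$ for the maps collapsing $Q$, $K_3$ and $K$ onto their top cells.
Then
\begin{equation*}
v\colon X_+\xrightarrow{\;g\;}Q\times\Sph^6\longrightarrow Q\wedge\Sph^6\xrightarrow{\;q\wedge1\;}\Sph^{31}
\end{equation*}
is an isomorphism on $H_{31}(-;\F_2)$.

Now let $\varepsilon\colon P\to\Sph^{29}$ be the homotopy fiber of $\Sph^{29}\to\Omega^\infty\Sigma^\infty\Sph^{29}$.
Since $29$ is odd, $P$ is simply connected with finite homotopy groups, so its reduced homology groups are finite.
A minimal cell structure \cite[Prop.~4C.1]{Hatcher} makes $P$ an increasing union of finite subcomplexes $P_j$, each of which has finite reduced homology and contains the $j$-skeleton.
By construction $\varepsilon|_{P_j}$ becomes nullhomotopic after finitely many suspensions.
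Define
\begin{equation*}
X_j=X_-\cup_{\theta\circ\Sigma\varepsilon}C\Sigma P_j\;\subset\; X_\infty=X_-\cup_{\theta\circ\Sigma\varepsilon}C\Sigma P.
\end{equation*}
Each $X_j$ is finite and $4$-connected.
Let $e\colon X_\infty\to X_+$ be the identity on $X_-$ and the cone on $\Sigma\varepsilon$ elsewhere.
The map $\varepsilon$ is a principal fibration with fiber $\Omega^\infty\Sigma^\infty\Sph^{28}$, so (F2) applies to it.
Maps that induce weak equivalences on spaces of maps to $T^\wedge$ are closed under homotopy pushouts.
Therefore
\begin{equation}\label{eq:miller}
e^*\colon[X_+,T^\wedge]\longrightarrow[X_\infty,T^\wedge]\quad\text{is bijective}
\end{equation}
for every simply connected finite complex $T$.

\medskip
\noindent\emph{Step 2: every $X=X_j$ satisfies} (a).
Take $R$ so large that $\Sigma^R\delta$ and $\Sigma^R(\varepsilon|_{P_j})$ are nullhomotopic.
The manifold $M$ is the double of $N'=N\times D^R$.
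Replace $\partial N'\to N'\simeq X$ by a fibration, with fiber $E$.
Since $\partial N'=(\partial N\times D^R)\cup(N\times\Sph^{R-1})$, the space $E$ is the join of $\Sph^{R-1}$ with the homotopy fiber of $\partial N\to N$.
Thus $E$ is an $R$-fold suspension.

For a space $Y$ over $X$, let $E_Y\to Y$ be the pullback of this fibration.
Let $M_Y$ be the homotopy pushout of $Y\leftarrow E_Y\to Y$, with $Y\subset M_Y$ as the first end.
Then $M_X\simeq M$, and over the base point we get $M_*\simeq\Sigma E$.
The retraction $M_X\to X$ has $R$-connected homotopy fiber $\Sigma E$, so $X\to M$ is $R$-connected.
In particular $H^5(M;\F_2)\neq0$, and Poincar\'e duality gives a nonzero cup product.
Hence $\cat(M)\geq2$.

The construction $Y\mapsto M_Y$ preserves homotopy pushouts, by the cube theorem \cite{Mather}.
For a suspension $\Sigma B$ over $X$, trivialize the fibration over the cone $CB\to\Sigma B$.
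This shows that $M_{\Sigma B}$ arises from $\Sigma B\vee\Sigma E$ by attaching the contractible space $CB\times CE$ along $(CB\times E)\cup(B\times CE)=B*E$.
So
\begin{equation}\label{eq:double}
M_{\Sigma B}\simeq(\Sigma B\vee\Sigma E)\cup C(B*E),
\end{equation}
compatibly with restriction to subcomplexes of $B$.

By a \emph{lift} of a map $f\colon Y\to M$ we mean a map $\lambda\colon Y\to G_2$ whose projection is homotopic to $f$.
A map to $G_2$ \emph{compresses} if it is homotopic to a map into $G_1$.
We use two extension rules.

\emph{Rule 1.} Given $f\colon Y\cup_\alpha CB\to M$, a lift $\lambda$ of $f|_Y$ extends to a lift of $f$ if $\lambda\circ\alpha$ compresses.

Indeed, the compressed map $B\to G_1$ is nullhomotopic in $M$.
So it factors through $F_1$ and is nullhomotopic in $G_2$.
Thus $\lambda$ extends over the cone.
The projection of the extension differs from $f$ by the action of an element of $[\Sigma B,M]$.
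That element lifts to $G_1$, and we use its lift to correct the extension.

\emph{Rule 2.} Let $B''=B\cup_\beta CB'$ with $\Sigma^R\beta$ nullhomotopic.
Let $Y'$ be a space over $X$ that is the homotopy pushout of $Y\xleftarrow{\alpha}\Sigma B\subset\Sigma B''$.
Let $\lambda$ be a lift of $M_Y\to M$ such that $\lambda(\Sigma E)\subset G_1$ and $\lambda\circ\alpha$ compresses.
Then $\lambda$ extends to a lift of $M_{Y'}\to M$ that sends $\Sigma B''$ into $G_1$.

To see this, choose a lift of $\Sigma B''\to M$ with values in $G_1$.
The homotopy pushout $M_Y\cup_{\Sigma B}\Sigma B''$ is the mapping cone of the difference of the two maps $\Sigma B\to M_Y\vee\Sigma B''$.
Rule 1 extends the two lifts over it.
Next, $\beta\wedge 1_E$ is nullhomotopic because $E$ is an $R$-fold suspension.
Hence $B''*E\simeq(B*E)\vee D$ under $B*E$, where $D=\Sigma^2B'\wedge E$.
By \eqref{eq:double},
\begin{equation*}
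M_{Y'}\simeq M_Y\cup_{M_{\Sigma B}}M_{\Sigma B''}\simeq(M_Y\cup_{\Sigma B}\Sigma B'')\cup CD,
\end{equation*}
and the last cone is attached by a map that factors through $\Sigma B''\vee\Sigma E$.
Our lift sends this wedge into $G_1$, so Rule 1 applies again.
This proves Rule 2.

Now lift $W\vee\Sigma E\to M$ to $G_1$.
By \eqref{eq:double} and Rule 1, this extends to a lift $\lambda$ on $M_W$.
Regard $X_-$ as the reduced double mapping cylinder of
\begin{equation*}
W\xleftarrow{(w_1,w_2,w_3)}S_1\vee S_2\vee S_3\subset K_1\vee K_2\vee K_3.
\end{equation*}
Rule 2, with $\beta=\Sigma\delta\vee\delta\vee\delta$, extends $\lambda$ to $M_{X_-}$ so that $W^+=W\vee K_1\vee K_2\vee K_3$ is sent into $G_1$.

We claim that $\lambda\circ\theta$ compresses.
The cylinder on $S_i$ is a cell attached to $W^+$; let $\eta_i\in\pi_{17-a_i}(X_-,W^+)$ be its class.
The class $\chi_i$ is represented by the top cell of $K_i$ together with the cylinder on $\delta_i$.
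As $\delta_i$ is a suspension, the image of $\chi_i$ modulo $W^+$ is $\pm\eta_i\circ\delta_i$.
By \eqref{eq:natural} and \eqref{eq:theta}, the image of $\theta$ in $\pi_{30}(X_-,W^+)$ is therefore $\big(\sum_i\pm[\eta_i,x_i]\big)\circ\omega$.
So the image of $\lambda\circ\theta$ in $\pi_{30}(G_2,G_1)$ has the form $\xi\circ\omega$, with $\xi\in\pi_{16}(G_2,G_1)$.

By (F3), the homotopy fiber of $G_1\to G_2$ is $F_1\times\Omega F_2$, and it maps to $G_1$ through $F_1$.
The $\Omega F_2$-component of $\xi\circ\omega$ vanishes because $\Sigma\omega=0$.
The $F_1$-component maps to zero in $\pi_{29}(G_1)$ because $\xi\circ\omega$ comes from $\pi_{30}(G_2)$.
But $\pi_*(F_1)\to\pi_*(G_1)$ is injective, since $\pi_*(G_1)\to\pi_*(M)$ is onto.
Hence $\xi\circ\omega=0$, which proves the claim.

Finally, apply Rule 2 with $Y=X_-$, $\alpha=\theta$ and $\beta=\varepsilon|_{P_j}$, so that $Y'\simeq X$.
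The result is a homotopy section of $G_2\to M$.
Thus $\cat(M)=2$.

\medskip
\noindent\emph{Step 3: a map to $K$.}
Let $\Psi$ be the space of paths in $Q\times\Sph^6$ from $Q\vee\Sph^6$ to the base point.
Let $\zeta\colon\Sigma\Psi\to\Sph^{31}$ be the canonical map $\Sigma\Psi\to Q\wedge\Sph^6$, $[\gamma,s]\mapsto\gamma(s)$, followed by $q\wedge1$.
We construct
\begin{equation}\label{eq:kappa}
\kappa\colon\Psi\to K\quad\text{with}\quad\Sigma(q\circ\kappa)\simeq\zeta.
\end{equation}

We first use an argument familiar from loop space decompositions (cf.\ \cite{BT}).
Write $Q=W_0\cup_{w_3}K_3$ and $\Pi=\Sph^5\times\Sph^6=W_0\cup_{w_3}D^{11}$, using mapping cylinders.
An extension $K_3\to D^{11}$ of the inclusion of $S_3=\Sph^{10}$ gives a map $Q\to\Pi$.
Let $\tilde W$ and $\tilde Q$ be the pullbacks of the path fibration of $\Pi$ to $W_0$ and $Q$.
Trivializing over $D^{11}$ gives homotopy pushouts
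\begin{equation*}
*\simeq\tilde W\cup_{S_3\times\Omega\Pi}(D^{11}\times\Omega\Pi),\qquad
\tilde Q\simeq\tilde W\cup_{S_3\times\Omega\Pi}(K_3\times\Omega\Pi).
\end{equation*}
The map $\Omega W_0\to\Omega\Pi$ has a homotopy section, so the fiber inclusion $\Omega\Pi\to\tilde W$ is nullhomotopic.
Thus $S_3\times\Omega\Pi\to\tilde W$ factors through a map
\begin{equation*}
(S_3\times\Omega\Pi)/(*\times\Omega\Pi)\longrightarrow\tilde W.
\end{equation*}
By the Mayer--Vietoris sequence of the first pushout, this is a homology equivalence.
Both spaces are simply connected, so it is a homotopy equivalence.
Hence the projection $S_3\times\Omega\Pi\to S_3$ extends over $\tilde W$.
Together with the projection $K_3\times\Omega\Pi\to K_3$, this gives $r\colon\tilde Q\to K_3$ such that $q\circ r$ is homotopic to $\tilde Q\to Q\xrightarrow{q}\Sph^{25}$.

The same section and loop multiplication give an equivalence $\Omega\tilde Q\times\Omega\Pi\simeq\Omega Q$.
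The loop map $\Omega q$ is constant on the second factor, since $q$ collapses $W_0$.
So $\Omega q\colon\Omega Q\to\Omega\Sph^{25}$ lifts to $\Omega K_3$, by projection to $\Omega\tilde Q$ followed by $\Omega r$.
Taking adjoints, we get $\ell\colon\Sigma\Omega Q\to K_3=\Sigma\Lambda$ with $q\circ\ell\simeq q\circ\ev$.
Define $\kappa$ as the composite
\begin{equation*}
\Psi\simeq\Sigma\Omega Q\wedge\Omega\Sph^6\xrightarrow{\ell\wedge1}\Sigma\Lambda\wedge\Omega\Sph^6\cong\Lambda\wedge\Sigma\Omega\Sph^6\xrightarrow{1\wedge\ev}\Lambda\wedge\Sph^6=K.
\end{equation*}
The maps $\Sigma\kappa$ and $\ell\wedge\ev$ differ by an interchange of two suspension coordinates, hence by a sign.
So (F4) gives \eqref{eq:kappa} up to sign.
Since $\Psi$ is a suspension, the sign can be absorbed into $\kappa$.

\medskip
\noindent\emph{Step 4: weak two-cones give special maps.}
Call a map $H\colon X_j\to\Sigma K$ \emph{special} if
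\begin{enumerate}
\item[(S1)] $\Sigma q\circ H\simeq v\circ e|_{X_j}$, and
\item[(S2)] for every simply connected $T$ of CW type, every based map $\rho\colon\Sigma K\to T$ and every $k$, if $\rho\circ H$ is nullhomotopic on the $(k+2)$-skeleton, then $\Sigma\rho^\flat\circ H\colon X_j\to\Sigma\Omega T$ is nullhomotopic on the $k$-skeleton.
\end{enumerate}
Suppose that (b) fails for $X_j$ and a weak two-cone $Z$.
We show that $X_j$ admits a special map.
Let $Z_*=Y\cup_iCA\to Z$ be as in the definition of a weak two-cone, and consider the composite
\begin{equation*}
Z_*\longrightarrow Z\longrightarrow X_j\xrightarrow{\;e\;}X_+\xrightarrow{\;g\;}Q\times\Sph^6.
\end{equation*}
Shrink the given cover of $Y$ to a closed cover.
After a homotopy, the first component of the composite sends the first closed set to the base point, and the second component does the same on the second.
This homotopy extends over the cone.
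So we may assume that $Y$ is sent into $Q\vee\Sph^6$ and the vertex to the base point.
The rays of the cone then define a map $A\to\Psi$.
Let $\varphi\colon A\to K$ be its composite with $\kappa$, and define $H\colon Z_*\to\Sigma K$ by
\begin{equation*}
H(Y)=*,\qquad H(a,s)=[\varphi(a),s].
\end{equation*}
Up to homotopy $H$ comes from a unique map on $Z$, which we restrict to $X_j$.
We call all three maps $H$.
Property (S1) follows from \eqref{eq:kappa}, because $[Z,\Sph^{31}]\to[Z_*,\Sph^{31}]$ is injective.

For (S2), suppose first that $\rho\circ H$ is nullhomotopic on all of $Z$, hence on $Z_*$.
A homotopy to the base point moves each $y\in Y$ around a loop $\psi_0(y)$, and moves the vertex around a loop $\mu$.
On the ray through $a\in A$, the homotopy is a square with sides $\rho^\flat(\varphi(a))$, $\psi_0(i(a))$, $\mu$ and a constant path.
These squares give a homotopy
\begin{equation*}
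\rho^\flat\circ\varphi\simeq\psi\circ i,\qquad\text{where}\quad\psi=\psi_0\cdot\mu^{-1}\colon Y\to\Omega T.
\end{equation*}
Hence $\Sigma\rho^\flat\circ H$ is homotopic to the member $t=0$ of the family
\begin{equation*}
y\mapsto[\psi(y),t],\qquad(a,s)\mapsto[\psi(i(a)),\max(s,t)],\qquad 0\leq t\leq1.
\end{equation*}
The member $t=1$ is constant.
So $\Sigma\rho^\flat\circ H$ is nullhomotopic on $Z_*$, hence on $Z$.

In general we may assume $k\leq\dim X_j$.
Let $T\to T'$ be the Postnikov section that kills $\pi_m$ for $m>k+1$.
The map from the $(k+2)$-skeleton of $X_j$ to $Z$ is $(k+2)$-connected.
So under the hypothesis of (S2), the composite $Z\to\Sigma K\to T'$ is nullhomotopic.
By the previous paragraph, so is $Z\to\Sigma\Omega T\to\Sigma\Omega T'$.
The last arrow is $(k+2)$-connected, and (S2) follows.

\medskip
\noindent\emph{Step 5: only finitely many $X_j$ admit special maps.}
Suppose instead that there are special maps $H_j$ for infinitely many $j$.
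The reduced homology of $X_j$ is finite outside degrees $5,6,25,26$.
In those degrees the homotopy groups of $\Sigma K\simeq\Sph^{16}\vee\Sph^{31}$ are finite.
So every group $H^m(X_j;\pi_m(\Sigma K))$ is finite, and $[X_j,\Sigma K]$ is finite by obstruction theory.
A diagonal argument and homotopy extension give $H_\infty\colon X_\infty\to\Sigma K$ whose restriction to each $X_i$ is homotopic to that of some $H_j$ with $j\geq i$.

By \eqref{eq:miller}, the composite of $H_\infty$ with $\Sigma K\to(\Sigma K)^\wedge$ is homotopic to $H_+\circ e$ for some $H_+\colon X_+\to(\Sigma K)^\wedge$.
By (S1), (F2) and \eqref{eq:miller}, the maps $(\Sigma q)^\wedge\circ H_+$ and $v$ agree in $[X_+,(\Sph^{31})^\wedge]$.
Hence
\begin{equation}\label{eq:degree}
H_+\ \text{is an isomorphism on}\ H_{31}(-;\F_2)\cong\F_2.
\end{equation}

Since $(\Sigma K)^\wedge$ is $15$-connected, $H_+$ factors through
\begin{equation*}
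X_+/W\simeq\Sph^{25}\vee\Sph^{25}\vee\Sph^{26}\vee\Sph^{31}.
\end{equation*}
The top cell splits off here because $\pi_4^s=\pi_5^s=0$.
For $m=25,26$, the group $\pi_m((\Sigma K)^\wedge)$ is the $2$-primary part of the finite group $\pi_m(\Sph^{16})=\Sigma\pi_{m-1}(\Sph^{15})$.
So on the first three summands, $H_+$ is given by $\Sigma\sigma$ for some $\sigma\colon\Sph^{24}\vee\Sph^{24}\vee\Sph^{25}\to\Sph^{15}$.
Let $U$ be the mapping cone of $\sigma$.
By the Blakers--Massey theorem,
\begin{equation*}
\pi_{30}(U,\Sph^{15})\cong\pi_{30}(\Sph^{25}\vee\Sph^{25}\vee\Sph^{26})\cong\pi_5^s\oplus\pi_5^s\oplus\pi_4^s=0.
\end{equation*}
Consequently
\begin{equation}\label{eq:survives}
\omega\ \text{has order exactly $2$ in}\ \pi_{29}(U).
\end{equation}

By \eqref{eq:degree}, the bottom cell of $\Sigma K$ and the restriction of $H_+$ to the last summand define a mod $2$ homology equivalence $\Sph^{16}\vee\Sph^{31}\to(\Sigma K)^\wedge$.
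So there is a map $(\Sigma K)^\wedge\to(\Sigma U)^\wedge$ that is the inclusion on $\Sph^{16}$ and is nullhomotopic on this $\Sph^{31}$.
Its composite with $H_+$ is nullhomotopic on all four summands.
Let $\rho\colon\Sigma K\to(\Sigma U)^\wedge$ be its restriction.
Then $\rho\circ H_\infty$ is nullhomotopic.
By (S2), $\Sigma\rho^\flat\circ H_\infty$ is nullhomotopic on every skeleton of $X_\infty$.

Let $h\colon\Omega\Sigma U\to\Omega\Sigma(U\wedge U)$ be the James--Hopf map, which is constant on $U$ \cite{Whitehead}.
Let
\begin{equation*}
\tau\colon\Sigma K\longrightarrow(\Sigma U\wedge U)^\wedge
\end{equation*}
be adjoint to $h^\wedge\circ\rho^\flat$.
Since $\tau$ factors through $\Sigma\rho^\flat$, the map $\tau\circ H_\infty$ is nullhomotopic on every skeleton.
By (F2) and \eqref{eq:miller}, $\tau^\wedge\circ H_+$ is nullhomotopic.
So \eqref{eq:degree} shows that $\tau$ is zero on $H_{31}(-;\F_2)$.

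We now compute this homomorphism directly.
By the James construction, the pair $(\Omega\Sigma U,U)$ is $29$-connected, and $\pi_{30}(\Omega\Sigma U,U)\cong\Z$ is generated by the top cell of $\Sph^{15}\times\Sph^{15}$.
This generator has boundary $\omega$, and $h$ takes it to a generator of $\pi_{31}(\Sigma U\wedge U)\cong H_{31}(\Sigma U\wedge U)\cong\Z$.
After a homotopy, $\rho^\flat\colon K\to(\Omega\Sigma U)^\wedge$ is the inclusion on $\Sph^{15}$.
It then takes the top cell of $K$ to $u$ times the generator, for some $u\in\Z_2$.
Taking boundaries gives $\omega=u\,\omega$ in $\pi_{29}(U)\otimes\Z_2$, so $u$ is odd by \eqref{eq:survives}.
But $\tau$ has degree $\pm u$ on the top cell, so it is nonzero on $H_{31}(-;\F_2)$.
This is a contradiction.

By Steps 2, 4 and 5, the complex $X=X_j$ satisfies (a) and (b) for all large $j$.
\end{proof}

It remains to prove Proposition~\ref{prop:cone}.
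The first half of the argument is the cross-section construction in the proof of \cite[Thm~2]{KS}, carried out on the unstable set.

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Let $\Phi$ be the flow of \eqref{eq:ode}.
Let $\Gamma$ be the set of points of $V^{-1}([c,c'])$ whose backward trajectories stay in $Z$.
It is compact.
Every trajectory converges to a critical point in each time direction, so $\Gamma=W^u\cap\{V\geq c\}$.
Thus $A=\Gamma\cap Y$ is compact and $Y\cup W^u=Y\cup\Gamma$.

On $\Gamma$, the function $V(x_*)-V$ is a strict Lyapunov function for the backward flow and vanishes only at $x_*$.
The forward trajectory of a point of $\Gamma\setminus\{x_*\}$ tends to a critical point below level $c$, so it meets $A$ exactly once.
Hence $(a,t)\mapsto\Phi^{-t}(a)$ is a continuous bijection $A\times[0,\infty)\to\Gamma\setminus\{x_*\}$.
By Dini's theorem, $V(\Phi^{-t}(a))\to V(x_*)$ uniformly in $a$.
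Since $\Gamma$ is compact, $\Phi^{-t}(a)\to x_*$ uniformly as well.
So the formula $(a,s)\mapsto\Phi^{\log(1-s)}(a)$, with the vertex sent to $x_*$, extends the identity of $Y$ to a continuous bijection $Y\cup CA\to Y\cup\Gamma$.
By compactness it is a homeomorphism.

For $t\geq0$, let $r_t\colon Z\to Z$ follow the flow for time $t$, stopping upon reaching $Y$.
This is jointly continuous because the flow is transverse to $V^{-1}(c)$.
The maps $r_t$ preserve $Y\cup\Gamma$, and $r_0$ is the identity.
The compact sets $r_t(Z)$ decrease to $Y\cup\Gamma$, so they eventually lie in any given neighborhood of it.

We may replace $T$ by a homotopy equivalent absolute neighborhood retract.
A map $Y\cup\Gamma\to T$ then extends to a neighborhood.
Composing the extension with $r_t$ for large $t$ gives a map on $Z$ whose restriction is homotopic to the original map.
This proves surjectivity.
If $f_0,f_1\colon Z\to T$ are homotopic on $Y\cup\Gamma$, then they are homotopic on a neighborhood of it.
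For large $t$ we get $f_0\simeq f_0\circ r_t\simeq f_1\circ r_t\simeq f_1$, which proves injectivity.
\end{proof}

\section*{Additional Comments}

The seven-cell complex $X_+$ (not counting the base point) would not serve in place of $X_j$.
It has a nonzero cup product in degree $31$.
By Poincar\'e duality, the boundary of a high-dimensional thickening of $X_+$ has a nonzero triple product, so its category is at least $3$.
Precomposing the top attaching map with $\Sigma\varepsilon$ removes this stable obstruction, while \eqref{eq:miller} preserves the unstable one used in Step 5.

The cone structure of Proposition~\ref{prop:cone} enters the proof of (S2), where all rays end at one vertex and so share one loop $\mu$.
A set that is merely contractible in the ambient space would not give this.
Indeed, $X$ itself has category at most $2$, being a homotopy retract of $M$, and it is not a weak two-cone.

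Finally, Theorem~\ref{th:main} gives only a lower bound for $\Crit(M)$, and only in category $2$.
We have not determined the least dimension in which \eqref{eq:question} fails, or whether it fails for each larger value of the category.

\end{document}
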